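\documentclass[10pt, a4paper, twoside]{amsart}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{q}[thm]{\bf Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{\it Remark}
\newtheorem*{not*}{\bf Notation}

\def\P{\mathbb{P}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\O{\mathcal{O}}
\def\V{\mathbb{V}}
\def\W{\mathbb{W}}
\def\E{\mathbb{E}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}

\subjclass[2010]{14C25, 14C30, 14J32}
\keywords{Bloch conjecture, Chow groups, Abel-Jacobi map, Noether-Lefschetz loci}
\title[Zero-cycles on extendable $3$-folds]
{Zero-cycles on extendable $3$-folds of Kodaira dimension zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

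\begin{document}

\begin{abstract}
The generalized Bloch conjecture predicts that $CH_{0}(X)=\Z$ for a smooth complex projective variety $X$ without holomorphic forms of positive degree.
We prove it for every $3$-fold of Kodaira dimension zero that is birational to a general hyperplane section of a projective $4$-fold other than a scroll.
The $4$-fold may have arbitrary singularities.
We show that the $3$-fold of Colliot-Th\'el\`ene and Voisin is of this kind.
This confirms the expected triviality of its Chow group of $0$-cycles, and makes Suzuki's example of a non-universal Abel-Jacobi map unconditional.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth complex projective variety.
We write $CH_{0}(X)$ for its Chow group of $0$-cycles and $A^{p}(X)$ for the group of algebraically trivial cycle classes of codimension $p$.
If $CH_{0}(X)=\Z$, then $H^{i}(X,\O_{X})=0$ for all $i>0$.
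The generalized Bloch conjecture \cite[Chapter 11]{V2} predicts the converse.
Its interest comes in part from the control that $CH_{0}$ gives over cycles of higher dimension.
If $X$ is a $3$-fold with $CH_{0}(X)=\Z$, then the Abel-Jacobi map identifies its homologically trivial $1$-cycles with the intermediate Jacobian \cite{BS},
and its third unramified cohomology group with $\Q/\Z$-coefficients is the defect of the integral Hodge conjecture \cite{CTV}.
Moreover, for any smooth projective curve $C$, Walker's lift \cite{W} of the Abel-Jacobi map is the universal regular homomorphism on $A^{3}(X\times C)$ \cite[Theorem 1.1]{S}.

For surfaces not of general type the conjecture is a theorem of Bloch, Kas and Lieberman \cite{BKL}.
A proof for all surfaces is given in the recent preprint \cite{O}, and the case of uniruled $3$-folds follows from it.
The next case is that of $3$-folds of Kodaira dimension zero.
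A typical example is the quotient of a Calabi-Yau $3$-fold by an automorphism of prime order that has isolated fixed points and does not preserve the $3$-form.
The literature treats particular families of such quotients \cite{H1}\cite{H2}; see \cite{V1}\cite{P} for other $3$-folds with an involution.

We prove the conjecture for all $3$-folds of Kodaira dimension zero that are extendable, in the birational sense of the following statement.

\begin{thm}\label{t}
Let $\overline{Y}\subset \P^{M}$ be an irreducible projective $4$-fold with arbitrary singularities, and let $X$ be a resolution of a general hyperplane section of $\overline{Y}$.
Assume that $\kappa(X)=0$ and $H^{i}(X,\O_{X})=0$ for all $i>0$.
Assume also that $\overline{Y}$ is not a scroll over $X$, that is, there is no dominant rational map $\overline{Y}\dashrightarrow X$ whose general fibers are lines.
Then $CH_{0}(X)=\Z$.
\end{thm}
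\begin{rem}
Every projective variety is a hyperplane section of a cone.
To remove the last assumption would therefore be to prove the conjecture for all $3$-folds of Kodaira dimension zero, and we do not achieve this.
\end{rem}

\begin{cor}\label{c}
Let $Y$ be a smooth projective rationally connected $4$-fold, with a linear system without fixed components that maps $Y$ birationally onto its image.
Let $X$ be a resolution of a general member.
If $\kappa(X)\leq 0$ and $H^{i}(X,\O_{X})=0$ for all $i>0$, then $CH_{0}(X)=\Z$.
\end{cor}

No condition is imposed on the base locus.
Thus the corollary applies to toric hypersurfaces whose monomials define a birational map, and to quotients of anticanonical hypersurfaces of Fano $4$-folds by finite groups, provided that the linear system of invariant hypersurfaces is birational on the quotient.

Our motivation is the following example of Colliot-Th\'el\`ene and Voisin \cite[Subsection 5.7]{CTV}.
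Let $\zeta$ be a primitive fifth root of unity, and let $\sigma$ be the automorphism of $\P^{1}\times \P^{3}$ given in coordinates $(y_{0}:y_{1})$, $(x_{0}:\cdots:x_{3})$ by
\[
\sigma^{*}y_{j}=\zeta^{j}y_{j},\qquad \sigma^{*}x_{i}=\zeta^{i}x_{i}.
\]
Take the zero locus of a very general $\sigma$-invariant form of bidegree $(3,4)$, and let $X$ be a resolution of its quotient by $\sigma$.
By \cite[Proposition 5.7]{CTV}, the groups $H^{i}(X,\O_{X})$ vanish for $i>0$, and the integral Hodge conjecture fails on $X$ even modulo torsion.
The example was designed as a $3$-fold that should have trivial $CH_{0}$.
Voisin \cite[Section 3]{V4} related this expectation to the generalized Hodge conjecture.
Suzuki \cite{S} showed that it would give a negative answer to Murre's question \cite{M} on the universality of the Abel-Jacobi map.
Ottem and Suzuki \cite{OS} then answered that question by means of a pencil of Enriques surfaces, leaving the original example open.
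We prove:

\begin{thm}\label{tC}
The $3$-fold $X$ of Colliot-Th\'el\`ene and Voisin has Kodaira dimension zero, and $CH_{0}(X)=\Z$.
Consequently, for a suitable elliptic curve $E$, the Abel-Jacobi map on $A^{3}(X\times E)$ is not universal among regular homomorphisms.
\end{thm}

The proof of Theorem \ref{t} has two steps.
The first is cohomological.

\begin{prop}\label{p}
Let $X$ be a smooth projective $3$-fold with $\kappa(X)=0$ and $H^{i}(X,\O_{X})=0$ for all $i>0$.
Then $N^{1}H^{3}(X,\Q)=H^{3}(X,\Q)$.
\end{prop}

The point is that an ample surface $S$ of high degree on a minimal model of $X$ moves with $p_{g}(S)+1$ parameters, so that Noether-Lefschetz loci are expected to be curves.
The method of producing $1$-cycles from divisors on moving surfaces is due to Voisin \cite{V1}\cite{V3}, and Totaro \cite{T} applied it on minimal models.
We obtain the necessary transversality from an Ax-Schanuel theorem \cite{BCFN}, following an idea of Eterovi\'c-Scanlon \cite{ES} and Khelifa-Urbanik \cite{KU}.

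The second step is a Lefschetz theorem for $0$-cycles, valid in any Kodaira dimension.

\begin{thm}\label{tL}
Let $Y$ be a smooth projective $4$-fold and $\phi\colon Y\rightarrow \P^{M}$ a morphism that is birational onto a non-degenerate image.
For a hyperplane $H_{b}$, put $X_{b}=\phi^{-1}(H_{b})$.
Assume that $N^{1}H^{3}(X_{b},\Q)=H^{3}(X_{b},\Q)$ for very general $b$.
Then the push-forward
\[
CH_{0}(X_{b})_{\Q}\rightarrow CH_{0}(Y)_{\Q}
\]
is injective whenever $X_{b}$ is smooth.
\end{thm}

Here we use Voisin's idea \cite{V4} of spreading cycles over the fiber square of the universal hyperplane section.
In contrast with her setting, the linear system need not be ample, the Chow groups of $Y$ are arbitrary, and the vanishing cycles may be homologous to zero.
In the last case the required relation comes from non-Cartier divisors on the nodal sections.

Section 2 contains the proof of Proposition \ref{p}, and Section 3 that of Theorem \ref{tL}.
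In Section 4 we deduce Theorem \ref{t} and its corollary.
We then find a Calabi-Yau model for a double cover of the example above, which gives Theorem \ref{tC}.
Appendix A proves the form of the Ax-Schanuel theorem that we need.
The results of \cite{O} are not used.

All varieties are defined over $\C$.

\begin{not*}
We denote by $N^{1}H^{3}(X,\Q)$ the space of classes vanishing on a dense Zariski open subset of $X$.
It is the sum of the Gysin images of $H^{1}(D,\Q)$ for smooth projective surfaces $D\rightarrow X$, hence a sub-Hodge structure \cite{D1}.
We use the minimal model program and abundance for $3$-folds freely \cite{KM}\cite{K}.
\end{not*}

\section{Noether-Lefschetz curves and the coniveau of $H^{3}$}

Let $X$ be as in Proposition \ref{p}.
The group $H^{3}(X,\Q)/N^{1}H^{3}(X,\Q)$ is a birational invariant.
We may therefore assume that $X$ is a resolution of a terminal $3$-fold $X_{0}$ with $K_{X_{0}}\sim_{\Q}0$, and that $X\rightarrow X_{0}$ is an isomorphism over the smooth locus.
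The singularities of $X_{0}$ are isolated and rational, hence Cohen-Macaulay.

By the lemma of Enriques-Severi-Zariski, $H^{0}$ and $H^{1}$ of a sufficiently negative twist of a reflexive sheaf on $X_{0}$ vanish.
Let $\Omega^{[1]}$ be the reflexive hull of $\Omega^{1}_{X_{0}}$.
We fix a very ample divisor $A$ on $X_{0}$ such that $\O(K_{X_{0}}+A)$ is globally generated and $H^{1}(X_{0},\Omega^{[1]}(-A))=0$.
We put $L=nA$ with $n\gg 0$, and keep the same letters for the pull-backs to $X$.
Let $B\subset |L|$ be the open set of smooth surfaces $S_{b}\subset X_{0}$.
They avoid the singular points, so we also regard them as surfaces in $X$.

\begin{lem}\label{l1}
For $S=S_{b}$, we have $H^{1}(S,\O_{S})=0$ and $\dim B=p_{g}(S)+1$.
\end{lem}
\begin{proof}
Kawamata-Viehweg vanishing gives $H^{i}(X,-L)=0$ for $i<3$.
Hence $H^{1}(S,\O_{S})=0$ and $p_{g}(S)=h^{3}(X,-L)=-\chi(X,-L)$.
Serre vanishing on $X_{0}$ gives $\dim B=\chi(X,L)-1$.
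Finally, by the Riemann-Roch formula,
\[
\chi(X,L)+\chi(X,-L)=2\chi(X,\O_{X})-\tfrac{1}{2}K_{X}\cdot L^{2}=2. \qedhere
\]
\end{proof}

The next lemma adapts a theorem of Green \cite{G} to the singular variety $X_{0}$.

\begin{lem}\label{l2}
The period map of the surfaces $S_{b}$ is an immersion on $B$.
\end{lem}
\begin{proof}
Let $S=S_{b}$.
For a fixed reflexive sheaf $\mathcal{R}$ on $X_{0}$ and $n\gg0$, we have
\begin{equation}\label{e1}
H^{0}(S,\mathcal{R}|_{S})=H^{0}(X_{0},\mathcal{R}).
\end{equation}
The group $\Aut^{0}(X_{0})$ is linear because $H^{1}(X_{0},\O)=0$, and then trivial because $X_{0}$ is not uniruled.
By \eqref{e1} we get $H^{0}(S,T_{X}|_{S})=0$, so the Kodaira-Spencer map $T_{b}B\rightarrow H^{1}(S,T_{S})$ is injective.
It remains to show that a non-zero class in $H^{1}(S,T_{S})$ has non-zero product with some section of $K_{S}$.
Put $D=(K_{X_{0}}+A)|_{S}$.
Then $K_{S}=D+(n-1)A$ and $T_{S}(D)=\Omega^{1}_{S}(-(n-1)A)$.

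Two general sections of $D$ define a finite scheme, with ideal $\mathcal{I}$, and an exact sequence
\[
0\rightarrow T_{S}\rightarrow T_{S}(D)^{\oplus 2}\rightarrow \mathcal{I}\otimes T_{S}(2D)\rightarrow 0.
\]
Since $K_{S}-2D$ is effective, $H^{0}(T_{S}(2D))$ embeds in $H^{0}(\Omega^{1}_{S})=0$.
Thus $H^{1}(T_{S})\rightarrow H^{1}(T_{S}(D))^{\oplus 2}$ is injective.

Let $\mathcal{Q}$ be the cokernel of $\O(-A)\rightarrow H^{0}(X_{0},A)^{\vee}\otimes \O$, a vector bundle on $X_{0}$.
By \eqref{e1} and the conormal sequence, $H^{0}(X_{0},\Omega^{[1]})$ embeds in $H^{0}(\Omega_{S}^{1})=0$.
The choice of $A$ now gives $H^{0}(X_{0},\Omega^{[1]}\otimes\mathcal{Q})=0$, so $H^{0}(S,\Omega^{1}_{X}\otimes \mathcal{Q}|_{S})=0$ by \eqref{e1}.
Serre duality and Serre vanishing give $H^{1}(X_{0},\mathcal{Q}(-L))=H^{2}(X_{0},\mathcal{Q}(-2L))=0$, so $H^{1}(S,\mathcal{Q}(-L)|_{S})=0$.
By the conormal sequence, $H^{0}(S,\Omega^{1}_{S}\otimes\mathcal{Q})=0$.
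The same holds after twisting by $-kA$, and so
\[
H^{1}(\Omega^{1}_{S}(-(k+1)A))\rightarrow H^{0}(X_{0},A)^{\vee}\otimes H^{1}(\Omega^{1}_{S}(-kA))
\]
is injective for all $k\geq 0$.
Hence a non-zero class in $H^{1}(T_{S})$ stays non-zero after multiplication by one suitable section of $D$ and $n-1$ suitable sections of $A$.
\end{proof}

The complement of $B$ in $|L|$ is the union of the dual hypersurface $X_{0}^{\vee}$, whose general point is a surface with one node, and of one hyperplane for each singular point of $X_{0}$.
The hypersurface $X_{0}^{\vee}$ is irreducible and the hyperplanes are linearly independent.
Let $\mathbb{H}$ be the local system on $B$ with fibers $H^{2}(S_{b},\Q)$.
Let $\V\subset \mathbb{H}$ be spanned by the vanishing cycles attached to $X_{0}^{\vee}$, and let $\V'$ be its orthogonal complement.
We write $V$, $V'$ for their fibers.

\begin{lem}\label{l3}
We have $\mathbb{H}=\V\oplus \V'$ as variations of Hodge structure.
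The local system $\V'$ becomes trivial after pull-back by a finite morphism $\P^{N}\rightarrow |L|$, where $N=\dim B$.
The period map of $\V$ is an immersion, and its monodromy group is Zariski dense in $O(V)$.
\end{lem}
\begin{proof}
The vanishing cycles $\delta$ satisfy $\delta^{2}=-2$ and are conjugate up to sign, and the reflections $s_{\delta}$ are the local monodromies around $X_{0}^{\vee}$.
By semisimplicity \cite{D1}, $V\cap V'$ has an invariant complement in $V$.
This complement contains $(s_{\delta}-1)V=\Q\delta$ for each $\delta$, so $V\cap V'=0$.
An invariant subspace of $V_{\C}$ either contains some $\delta$ or is orthogonal to all of them, so $V$ is absolutely irreducible.
As the $s_{\delta}$ act trivially on $V'$, the local systems $\V$ and $\V'$ have no common constituent.
They are therefore subvariations of $\mathbb{H}$.

The local system $\V'$ extends to the complement of the hyperplanes, whose fundamental group is abelian and generated by meridians.
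Its monodromy is semisimple and the meridians act quasi-unipotently, so they act with finite order.
Thus $\V'$ is trivialized by a covering $(z_{i})\mapsto (z_{i}^{m})$, in coordinates adapted to the hyperplanes.

By the theorem of the fixed part, the period map of $\V'$ is locally constant.
By Lemma \ref{l2}, that of $\V$ is an immersion, and so the monodromy of $\V$ is infinite.
It is then Zariski dense in $O(V)$, by Deligne's alternative for groups generated by a conjugacy class of reflections \cite[Section 4.4]{D2}.
\end{proof}

In particular $V^{1,1}\neq 0$ by Griffiths transversality, and $\dim V\geq 5$ because $\dim B$ is large.

Let $P\subset H^{3}(X,\Q)$ be the orthogonal complement of $N^{1}H^{3}(X,\Q)$ for the intersection form, and put $T=P^{\vee}$.
We have to prove that $P=0$.
Since $H^{5}(X,\Q)=0$, the intersection form polarizes $H^{3}(X,\Q)$, so
\begin{equation}\label{e2}
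P\cap N^{1}H^{3}(X,\Q)=0.
\end{equation}
Consider the exact sequence of rational cohomology groups
\[
0\rightarrow H^{2}(S_{b})/H^{2}(X)\rightarrow H^{3}(X,S_{b})\rightarrow H^{3}(X)\rightarrow 0.
\]
The image of $H^{2}(X)$ lies in $V'$.
Dividing by $V'$ and restricting to $P$, we obtain an admissible variation of mixed Hodge structure $\E$ on $B$.
With its dual $\W$, it fits into exact sequences
\[
0\rightarrow \V\rightarrow \E\rightarrow P\rightarrow 0,\qquad 0\rightarrow T\rightarrow \W\xrightarrow{\ \partial\ } \V\rightarrow 0.
\]
An element $w$ of a fiber $W$ of $\W$ is represented by a $3$-chain in $X$ whose boundary lies in $S_{b}$ and has class $\partial w$.
Let $G\cong \Hom(V,T)\rtimes O(V)$ be the group of automorphisms of $W$ that are trivial on $T$ and orthogonal on $V$.

\begin{lem}\label{l4}
The monodromy group of $\W$ is Zariski dense in $G$.
\end{lem}
\begin{proof}
Its Zariski closure maps onto $O(V)$.
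As $V$ is absolutely irreducible, the kernel is $\Hom(V,T')$ for a subspace $T'\subset T$.
Suppose that $T'\neq T$.
The monodromy acts on $W/T'$ through $O(V)$, so the extension $\W/T'$ splits.
Hence some non-zero $\alpha\in P$ lifts to a flat section of $\E$.

Let $\pi\colon\mathcal{S}\rightarrow B$ be the universal surface and $p\colon \mathcal{S}\rightarrow X$ the projection.
We have $R^{1}\pi_{*}\Q=R^{3}\pi_{*}\Q=0$, so the Leray spectral sequence attaches to $p^{*}\alpha$ a class $e\in H^{1}(B,\mathbb{H})$.
Up to sign, its component in $H^{1}(B,\V)$ is the obstruction to lifting $\alpha$ to $\E$, so this component is zero.

To treat the other component, take the covering $\P^{N}\rightarrow |L|$ of Lemma \ref{l3} and a dense open set $\widetilde{B}\subset \P^{N}$ lying over $B$.
The pull-back $H^{1}(B,\V')\rightarrow H^{1}(\widetilde{B},\V')$ is injective.
Let $\overline{\mathcal{S}}$ be a smooth projective compactification of $\mathcal{S}\times_{B}\widetilde{B}$ with morphisms $\overline{\pi}$ to $\P^{N}$ and $\overline{p}$ to $X$.
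By the global invariant cycle theorem \cite{D1}, a flat section $\eta$ of $\V'$ over $\widetilde{B}$ comes from a class $\overline{\eta}\in H^{2}(\overline{\mathcal{S}},\Q)$.
Then $\langle e,\eta\rangle\in H^{1}(\widetilde{B},\Q)$ is the restriction of
\[
\overline{\pi}_{*}(\overline{p}^{*}\alpha\cup\overline{\eta})\in H^{1}(\P^{N},\Q)=0.
\]
Since $\V'$ is trivial on $\widetilde{B}$, we conclude that $e=0$.

Therefore $p^{*}\alpha=\pi^{*}\beta$ for some $\beta\in H^{3}(B,\Q)$.
We have $(A^{2}\cdot L)\beta=\pi_{*}p^{*}(\alpha\cup A^{2})=0$, so $p^{*}\alpha=0$.
Now $\mathcal{S}$ is a dense open subset of a projective bundle over $X$, so $p$ has a rational section.
It follows that $\alpha\in N^{1}H^{3}(X,\Q)$, which contradicts \eqref{e2}.
\end{proof}

Let $F^{2}\mathcal{V}\subset F^{2}\mathcal{E}$ be the Hodge subbundles of $\V\otimes \O_{B}$ and $\E\otimes\O_{B}$.

\begin{lem}\label{l5}
Let $\mathcal{F}$ be either $F^{2}\mathcal{V}$ or $F^{2}\mathcal{E}$.
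Let $b\in B$ be very general, and let $w$ be a flat section of $\W_{\C}$ near $b$ with $(\partial w)^{2}\neq 0$.
Then the locus where $w$ annihilates $\mathcal{F}$ has dimension at most $\max(0,\dim B-\operatorname{rank}\mathcal{F})$ at $b$.
\end{lem}
\begin{proof}
We first show that the connected algebraic monodromy group $G'$ of $\W$ on the smooth locus of any irreducible subvariety $B'\ni b$ of positive dimension is the identity component $G^{0}$.
By Andr\'e's theorem \cite[Theorem 1]{A}, the connected algebraic monodromy group of an admissible variation of mixed Hodge structure is a normal subgroup of the Mumford-Tate group at a Hodge generic point.
The point $b$ is Hodge generic for $B$, and so is any point above it for a resolution of $B'$.
By Lemma \ref{l4}, it follows that $G'$ is normal in $G^{0}$.
Its image in $SO(V)$ is non-trivial, since the period map of $\V$ is not constant on $B'$.
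Hence this image is $SO(V)$.
Taking commutators with $\Hom(V,T)$, we see that $G'$ contains $\Hom(V,T)$, so $G'=G^{0}$.

Let $W$ be the fiber at $b$.
Let $\mathcal{P}\rightarrow B$ be the principal $G_{\C}$-bundle of isomorphisms $u\colon W_{\C}\rightarrow \W_{b',\C}$ that are the identity on $T$ and isometries on $V$.
It is algebraic and carries the Gauss-Manin connection.
The orbit of $w$ under $G_{\C}$ is the hypersurface $\{w' \mid (\partial w')^{2}=(\partial w)^{2}\}$, which is transverse to every linear subspace of $W_{\C}$.
Therefore the algebraic subset
\[
Z=\{(b',u)\in \mathcal{P}\mid u(w)\text{ annihilates }\mathcal{F}_{b'}\}
\]
has pure codimension $\operatorname{rank}\mathcal{F}$.
Let $\mathcal{N}$ be an irreducible component at $b$ of the locus in the statement.
Parallel transport lifts it to the intersection of $Z$ with a horizontal leaf.
If the asserted bound fails for $\mathcal{N}$, then $\dim \mathcal{N}>0$ and $\dim Z<\dim\mathcal{N}+\dim G$.
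The Lie algebra of $G$ is perfect, so Lemma \ref{lA} shows that $G'\neq G^{0}$ for the Zariski closure $B'$ of $\mathcal{N}$.
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p}]
Suppose that $P\neq 0$, so that $g=\dim F^{2}P_{\C}>0$.
Let $r$ be the rank of $F^{2}\mathcal{V}$.
By Lemma \ref{l1}, we have $d=\dim B-r\geq 1$.

Let $\Omega\subset B$ be a small ball around a very general point $b$.
Choose a frame $\omega_{1},\dots,\omega_{r+g}$ of $F^{2}\mathcal{E}$ on $\Omega$ whose first $r$ members span $F^{2}\mathcal{V}$ and whose last $g$ members lift a fixed basis of $F^{2}P_{\C}$.
For $w\in W_{\C}$, define holomorphic maps
\[
f_{w}=(\langle w,\omega_{i}\rangle)_{i\leq r}\colon \Omega\rightarrow \C^{r},\qquad a_{w}=(\langle w,\omega_{i}\rangle)_{i>r}\colon \Omega\rightarrow \C^{g}.
\]
By adding an element of $T_{\C}$ to $w$, we can translate $a_{w}$ by any constant without changing $f_{w}$ or $\partial w$.

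Take a real $w$ such that $\partial w$ is non-zero and of type $(1,1)$ at $b$.
Then $f_{w}(b)=0$, and $(\partial w)^{2}<0$ by the Hodge index theorem.
We apply Lemma \ref{l5} to $w$ and $F^{2}\mathcal{V}$, and to a suitable translate of $w$ and $F^{2}\mathcal{E}$.
It shows that, at $b$, the fiber of $f_{w}$ has dimension $d$, while the fiber of $(f_{w},a_{w})$ has dimension at most $\max(0,d-g)<d$.
By the first property, the map
\[
W_{\C}\times \Omega\rightarrow W_{\C}\times \C^{r},\qquad (w',b')\mapsto (w',f_{w'}(b'))
\]
is equidimensional, hence open, near $(w,b)$.
The second property persists near $(w,b)$ by semicontinuity of the fiber dimension.
So there are a rational $w'\in W$ and a point $b'\in f_{w'}^{-1}(0)$ at which the fiber of $(f_{w'},a_{w'})$ has dimension less than $d$.
Since $f_{w'}^{-1}(0)$ has dimension at least $d$ at $b'$, the map $a_{w'}$ takes uncountably many values on $f_{w'}^{-1}(0)$.

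After scaling, $w'$ is represented by an integral chain.
For $c\in f_{w'}^{-1}(0)$, its boundary is of type $(1,1)$ on $S_{c}$, so it is the class of a divisor $Z_{c}$.
Thus $w'$ is represented by a chain in $X$ with boundary $Z_{c}$.
A class in $F^{2}H^{3}(X,\C)$ has a unique lift to $F^{2}H^{3}(X,|Z_{c}|;\C)$, and the Abel-Jacobi invariant of $Z_{c}$ is obtained by evaluating these lifts on such a chain.
Hence $a_{w'}(c)$ represents the image of this invariant in
\[
(F^{2}P_{\C})^{\vee}/H_{3}(X,\Z).
\]
Algebraically trivial cycles have image zero there, because $P$ is orthogonal to $N^{1}H^{3}(X,\Q)$.
As $X$ has only countably many $1$-cycles modulo algebraic equivalence, $a_{w'}$ takes countably many values on $f_{w'}^{-1}(0)$.
This contradiction proves that $P=0$.
\end{proof}

\section{Nodal hyperplane sections and decomposition of the diagonal}

We use the notation of Theorem \ref{tL}.
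Put $\overline{Y}=\phi(Y)$, let $\Pi$ be the dual space of $\P^{M}$, and let $i_{b}\colon X_{b}\rightarrow Y$ be the inclusion.
Choose a dense open set $U\subset Y$ with $U=\phi^{-1}(\phi(U))$ that maps isomorphically onto an open subset of $\overline{Y}$.
We put
\[
\mathcal{X}=\{(b,x)\in \Pi\times U\mid x\in X_{b}\},\qquad I=\{(b,x,y)\in \Pi\times U\times Y\mid x,y\in X_{b}\}.
\]
The relative diagonal $\Delta=\{x=y\}\subset I$ is irreducible of dimension $M+3$.
If $x\in U$ and $y\neq x$, then $\phi(x)\neq\phi(y)$.
So $I-\Delta$ is a $\P^{M-2}$-subbundle of the trivial bundle with fiber $\Pi$ over the complement of the diagonal in $U\times Y$.
In particular, the inclusion $\iota\colon I\rightarrow \Pi\times U\times Y$ is a regular embedding of codimension $2$.
By the projective bundle formula and the localization sequence, every $(M+3)$-cycle $\Gamma$ on $I$ can be written as
\begin{equation}\label{e3}
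\Gamma=c\Delta+\iota^{*}\xi\quad\text{in }CH_{M+3}(I)_{\Q},\qquad c\in \Q,\quad \xi\in CH^{3}(\Pi\times U\times Y)_{\Q}.
\end{equation}

\begin{lem}\label{l6}
The conclusion of Theorem \ref{tL} holds in each of the following cases:
\begin{enumerate}
\item[(i)] there is a relation \eqref{e3} in which $c\neq 0$ and the support of $\Gamma$ does not dominate $\mathcal{X}$;
\item[(ii)] $\overline{Y}$ is covered by lines.
\end{enumerate}
\end{lem}
\begin{proof}
It suffices to find $Z\in CH^{3}(Y\times Y)_{\Q}$ and $m\neq 0$ such that
\[
m[x]=i_{b}^{*}Z_{*}[x]\quad\text{in }CH_{0}(X_{b})_{\Q}
\]
for general $(b,x)\in\mathcal{X}$.
Indeed, by specialization this equality then holds for every smooth $X_{b}$ and every $x\in X_{b}$, and $m^{-1}i_{b}^{*}Z_{*}$ is a left inverse of $(i_{b})_{*}$.

In case (i), the restriction of $\xi$ to $\{b\}\times U\times Y$ does not depend on $b$.
Let $Z$ be an extension of it to $Y\times Y$.
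Restricting \eqref{e3} to a general fiber of $I\rightarrow \mathcal{X}$ gives the equality with $m=-c$.

In case (ii), choose an irreducible $3$-dimensional family of lines covering $\overline{Y}$.
Let $Z$ be the closure of the set of pairs of points of $U$ on a common line of the family.
For general $x$, the cycle $Z_{*}[x]$ is the sum of the strict transforms of the $m>0$ lines of the family through $\phi(x)$.
A general $X_{b}$ through $x$ meets each of them only at $x$, and transversally.
\end{proof}

If the dual variety $\overline{Y}^{\vee}\subset \Pi$ is not a hypersurface, then $\overline{Y}$ is covered by lines by the biduality theorem.
Assume from now on that it is a hypersurface, and let $b_{0}$ be a general point of it.
By biduality, $X_{b_{0}}\cap U$ has exactly one singular point $x_{0}$, an ordinary node.
There are no singular points outside $U$.
To see this, stratify $Y-U$ by smooth varieties mapping submersively onto smooth locally closed subvarieties $\Sigma\subset \P^{M}$.
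If $X_{b}$ is singular at a point of a stratum, then $b$ lies in the dual variety of the corresponding $\overline{\Sigma}$.
This dual variety is irreducible and differs from $\overline{Y}^{\vee}$ by biduality, so it does not contain $b_{0}$.

By the Morse lemma with parameters, there are analytic coordinates $(t,s)\in \C\times\C^{M-1}$ on $\Pi$ at $b_{0}$, and coordinates $u\in \C^{4}$ on $Y$ near $x_{0}$ depending on $(t,s)$, in which
\begin{equation}\label{e4}
X_{(t,s)}=\{q(u)=t\}
\end{equation}
for a non-degenerate quadratic form $q$.
For $b=(t,s)$ with $t\neq 0$, let $\delta\subset X_{b}\cap U$ be the vanishing $3$-sphere.
Whether $[\delta]\in H_{3}(X_{b},\Q)$ is zero does not depend on the general point $b_{0}$.

\begin{lem}\label{l7}
Assume that $[\delta]\neq 0$ and that $N^{1}H^{3}(X_{b},\Q)=H^{3}(X_{b},\Q)$ for very general $b$.
Then condition {\rm (i)} of Lemma \ref{l6} holds.
\end{lem}
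\begin{proof}
For very general $b$, there is a smooth projective surface $D$, possibly disconnected, with a morphism $j\colon D\rightarrow X_{b}$ such that $j_{*}\colon H^{1}(D,\Q)\rightarrow H^{3}(X_{b},\Q)$ is onto.
Let $\pi_{3}\in H^{3}(X_{b},\Q)^{\otimes 2}$ be the K\"unneth component of the diagonal.
By semisimplicity it lifts to a Hodge class in $H^{1}(D,\Q)^{\otimes 2}$, which is the class of a $\Q$-divisor on $D\times D$.
So $\pi_{3}$ is the class of a cycle supported on $j(D)\times j(D)$.

Relative Hilbert schemes have countably many components, so such cycles fit into a family over a generically finite cover of an open subset of $\Pi$ (compare \cite[Section 2]{V4}).
Push this family forward, divide by the degree of the cover, and take its closure in $I$.
We obtain an $(M+3)$-cycle $\Gamma$ that does not dominate $\mathcal{X}$ and has class $\pi_{3}$ on a general fiber $(X_{b}\cap U)\times X_{b}$ of $I\rightarrow \Pi$.

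Write $\Gamma$ as in \eqref{e3} and take a general $b$ near $b_{0}$.
Choose $\delta'\in H_{3}(X_{b},\Q)$ with $\delta\cdot\delta'\neq 0$, and evaluate cycle classes on $\delta\times \delta'$.
The cycles $\Gamma$ and $\Delta$ give the same non-zero number.
The class $\iota^{*}\xi$ gives zero, because $\delta$ bounds in $U$.
Thus $c=1$.
\end{proof}

\begin{lem}\label{l8}
Assume that $[\delta]=0$.
Then condition {\rm (i)} of Lemma \ref{l6} holds.
\end{lem}
\begin{proof}
All homology groups have rational coefficients.
Let $\widetilde{X}$ be the blow-up of $X_{b_{0}}$ at $x_{0}$, let $Q\cong \P^{1}\times \P^{1}$ be the exceptional divisor, and let $\ell_{1},\ell_{2}$ be lines of its two rulings.
In the exact sequence
\[
H_{3}(X_{b})\rightarrow H_{3}(X_{b},X_{b}-\delta)=\Q\rightarrow H_{2}(X_{b}-\delta),
\]
the first map is the intersection with $\delta$, so it is zero.
Hence the $2$-sphere linking $\delta$ has non-zero class in $X_{b}-\delta$, which is homeomorphic to $\widetilde{X}-Q$.
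Since $H_{1}(Q)=0$, its class in $H_{2}(\widetilde{X})$ is also non-zero.
This class comes from a tubular neighborhood of $Q$ and has intersection number zero with $Q$, so it is a multiple of $\ell_{1}-\ell_{2}$.
Homological and numerical equivalence agree for $1$-cycles, so there is a prime divisor $\widetilde{D}\neq Q$ with
\[
k=\widetilde{D}\cdot(\ell_{1}-\ell_{2})\neq 0.
\]
Let $D\subset X_{b_{0}}$ be its image.
Near $x_{0}$, the variety $X_{b_{0}}$ is the cone $C=\{q(u)=0\}$.
The Borel-Moore homology group $H_{4}^{BM}(C)$ is spanned by the class of a plane $\Lambda\subset C$, and $[D]=\pm k[\Lambda]$.

Such divisors fit into a flat family $\mathcal{D}\rightarrow \Sigma$, where $\Sigma$ is a finite \'etale cover, of some degree $e$, of a dense open subset of $\overline{Y}^{\vee}$.
Let $\Gamma$ be the closure in $I$ of the push-forward of $\mathcal{D}\times_{\Sigma}\mathcal{D}$.
It has dimension $(M-1)+4=M+3$ and does not dominate $\mathcal{X}$.
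Write it as in \eqref{e3}, and take $b_{0}$ general with respect to this family.

By \eqref{e4}, near $(b_{0},x_{0},x_{0})$ the variety $I$ is the product of the $s$-space with the cone
\[
C'=\{(u,v)\in \C^{8}\mid q(u)=q(v)\}
\]
over a smooth quadric $Q'$ of dimension $6$.
On the slice $s=0$, the cycle $\Gamma$ cuts out $\sum_{i=1}^{e}D_{i}\times D_{i}$, where $[D_{i}]=\pm k[\Lambda]$.
Therefore
\[
[\Gamma]|_{C'-\{0\}}=ek^{2}[\Lambda\times \Lambda]\quad\text{in }H^{6}(C'-\{0\})=H^{6}(Q')/\Q h^{3},
\]
where $h$ is the hyperplane class.
The right hand side is non-zero, since the class of a linear $\P^{3}\subset Q'$ is not proportional to $h^{3}$.
On the other hand, the class of $\iota^{*}\xi$ vanishes on $C'-\{0\}$, because our neighborhood lies in a contractible open subset of $\Pi\times U\times Y$.
Thus $c\neq 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tL}]
If $\overline{Y}^{\vee}$ is not a hypersurface, apply Lemma \ref{l6} (ii).
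Otherwise Lemma \ref{l7} or Lemma \ref{l8} allows us to apply Lemma \ref{l6} (i).
\end{proof}

\section{Extendable $3$-folds and the example of Colliot-Th\'el\`ene and Voisin}

\begin{lem}\label{l9}
Under the assumptions of Theorem \ref{t}, a resolution $\phi\colon Y\rightarrow\overline{Y}$ satisfies $CH_{0}(Y)_{\Q}=\Q$.
\end{lem}
\begin{proof}
We may assume that $\overline{Y}$ is non-degenerate and that $X=X_{b}$ for a general $b\in \Pi$.
If $K_{Y}$ were pseudo-effective, then $K_{Y}+X$ would be big and $X$ would be of general type.
So $Y$ is uniruled \cite{BDPP}.
Let $f\colon Y\dashrightarrow R$ be the maximal rationally connected fibration, with $R$ smooth and projective.
Then $R$ is not uniruled \cite{GHS}, $\dim R\leq 3$, and $CH_{0}(Y)_{\Q}\cong CH_{0}(R)_{\Q}$.
The divisor $X$ dominates $R$, so $R$ has no holomorphic forms of positive degree.

If $\dim R\leq 2$, then $R$ is a point or a surface with $p_{g}=q=0$.
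A variety of Kodaira dimension zero cannot dominate a surface of general type \cite{Vi}.
Hence $CH_{0}(R)=\Z$ by \cite{BKL}.

Suppose that $\dim R=3$, so that the general fibers of $f$ are curves.
Their images in $\overline{Y}$ are not lines, for otherwise $X\dashrightarrow R$ would be birational and $\overline{Y}$ would be a scroll over $X$.
So their dual varieties are hypersurfaces in $\Pi$.
By biduality these hypersurfaces move, and hence they cover a dense subset of $\Pi$.
Let $\Theta$ be the set of pairs $(y,b)$ such that $X_{b}$ is tangent at $y$ to the fiber of $f$, where $y$ runs over a sufficiently small dense open subset of $Y$.
It is irreducible of dimension $M+2$, it dominates both $\Pi$ and $R$, and it is generically finite over its image in $R\times \Pi$.
Thus, for general $b$, the fiber $\Theta_{b}$ is a surface along which $X_{b}\dashrightarrow R$ is ramified.
Its components map onto surfaces in $R$, and these cover a dense subset of $R$ as $b$ varies.

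The non-uniruled $3$-fold $R$ has a non-zero pluricanonical form, whose pull-back to $X_{b}$ vanishes along $\Theta_{b}$.
The canonical class of a minimal model of $X_{b}$ is numerically trivial.
So every component of a pluricanonical divisor of $X_{b}$ is contracted in the minimal model program, and is uniruled.
Hence $R$ is covered by uniruled surfaces, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t}]
We keep the notation above.
By Proposition \ref{p}, the assumption of Theorem \ref{tL} is satisfied.
That theorem and Lemma \ref{l9} give $CH_{0}(X)_{\Q}=\Q$.
Since the Albanese variety of $X$ is trivial, $CH_{0}(X)$ is torsion-free by Roitman's theorem \cite{R}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c}]
Resolve the base locus, and apply Theorem \ref{tL} and Roitman's theorem, noting that $CH_{0}(Y)=\Z$.
The assumption on the coniveau holds by Proposition \ref{p} if $\kappa(X)=0$, and by \cite{BS} if $X$ is uniruled.
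\end{proof}

\begin{proof}[Proof of Theorem \ref{tC}]
The invariant monomials of bidegree $(3,4)$ are
\[
y_{0}^{3-j}y_{1}^{j}x^{a},\qquad 0\leq j\leq 3,\quad \textstyle\sum a_{i}=4,\quad j+a_{1}+2a_{2}+3a_{3}\equiv 0 \bmod 5.
\]
The quotient by $\sigma$ of the open torus of $\P^{1}\times\P^{3}$ has character lattice
\[
\Xi=\{(j,a)\in \Z\times\Z^{4}\mid \textstyle\sum a_{i}=0,\ j+a_{1}+2a_{2}+3a_{3}\equiv 0 \bmod 5\}.
\]
In the coordinates $(j,a_{1},a_{2},a_{3})$, it has index $5$ in $\Z^{4}$.
Divide the invariant monomials
\[
y_{0}^{3}x_{0}^{2}x_{2}x_{3},\quad y_{0}^{3}x_{0}x_{1}x_{2}^{2},\quad y_{0}^{3}x_{0}x_{1}^{2}x_{3},\quad y_{0}^{2}y_{1}x_{0}^{2}x_{2}^{2}
\]
by $y_{0}^{3}x_{0}^{4}$.
We get the characters $(0,0,1,1)$, $(0,1,2,0)$, $(0,2,0,1)$, $(1,0,2,0)$, whose determinant is $\pm 5$.
They generate $\Xi$, so the invariant forms map the rational $4$-fold $(\P^{1}\times\P^{3})/\sigma$ birationally onto its image.

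Next we prove that $\kappa(X)\leq 0$.
Setting $v=(2j+a_{0}+3a_{1}+2a_{3})/5$ defines an isomorphism $(j,a)\mapsto (v,a)$ of $\Xi$ onto
\[
\Xi'=\{(v,a)\in \Z\times \Z^{4}\mid \textstyle\sum a_{i}=0,\ v+a_{0}+a_{1}\equiv 0 \bmod 2\}.
\]
Indeed, $2j+a_{0}+3a_{1}+2a_{3}\equiv 2(j+a_{1}+2a_{2}+3a_{3})+\sum a_{i} \bmod 5$, and the inverse is given by $j=(5v-a_{0}-3a_{1}-2a_{3})/2$.
Take another copy of $\P^{1}\times\P^{3}$, with coordinates $(z_{0}:z_{1})$, $(x_{0}:\cdots:x_{3})$.
Then $\Xi'$ is the character lattice of the quotient of its torus by the involution that changes the signs of $z_{1},x_{0},x_{1}$.
On ratios of invariant monomials, the isomorphism is induced by
\[
y_{0}^{3-j}y_{1}^{j}x^{a}\mapsto z_{0}^{2-v}z_{1}^{v}x^{a},\qquad v=\frac{2j+a_{0}+3a_{1}+2a_{3}-4}{5}.
\]
Here $v$ is an integer and its numerator lies between $-4$ and $14$, so $v\in\{0,1,2\}$.
Therefore $X$ is dominated by an irreducible component $Z$ of a hypersurface of bidegree $(2,4)$ in $\P^{1}\times\P^{3}$.
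By adjunction, $\omega_{Z}^{-1}$ is globally generated.
So the plurigenera of a resolution of $Z$ are at most $1$, and the same holds for $X$.

Corollary \ref{c} now gives $CH_{0}(X)=\Z$.
The integral Hodge conjecture holds on uniruled $3$-folds \cite[Theorem 2]{V3} and fails on $X$, so $\kappa(X)=0$.
Finally, \cite[Theorem 1.3]{S} provides the required elliptic curve for any variety whose $CH_{0}$ is supported on a surface and whose algebraic classes in degree $4$ form a non-primitive sublattice modulo torsion.
The second condition holds for $X$ by \cite[Proposition 5.7]{CTV}.
\end{proof}

\begin{rem}
Corollary \ref{c} also covers $3$-folds whose canonical class has order greater than $2$.
Let $\tau$ act on $\P^{4}$ by $\tau^{*}x_{i}=\zeta^{i}x_{i}$ for $i\in \Z/5$.
Let $Z$ be defined by a general quintic form $F$ with $\tau^{*}F=\zeta F$.
It is smooth, since $\sum x_{i}^{4}x_{i+1}$ is such a form.
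The quotient $Z/\tau$ has five terminal points of type $\frac{1}{5}(2,3,4)$, and its canonical class has order $5$.
The functions $x_{i-1}x_{i+1}/x_{i}^{2}$ generate the function field of $\P^{4}/\tau$, and each of them is a ratio of two monomials of $F$.
Hence a resolution of $Z/\tau$ has $CH_{0}=\Z$.
\end{rem}

Proposition \ref{p} needs no extension of $X$, but for a cone Theorem \ref{tL} gives no information.
We are left with the following question.

\begin{q}
Let $X$ be a smooth projective $3$-fold with $\kappa(X)=0$ and $H^{i}(X,\O_{X})=0$ for all $i>0$, all of whose extensions are scrolls.
Is $CH_{0}(X)=\Z$?
\end{q}

\begin{appendix}

\section{A lemma of Ax-Schanuel type}
The following is a special case of \cite[Theorem A]{BCFN}.
We include the argument of that paper for the reader's convenience.

\begin{lem}\label{lA}
Let $G$ be a complex linear algebraic group whose Lie algebra satisfies $[\mathfrak{g},\mathfrak{g}]=\mathfrak{g}$.
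Let $\mathcal{P}\rightarrow B$ be a principal $G$-bundle with a flat algebraic connection over a smooth variety.
Let $\mathcal{N}$ be an irreducible analytic germ in a horizontal leaf, $Z\subset \mathcal{P}$ its Zariski closure, and $B'$ the closure of the image of $Z$ in $B$.
If $\dim Z<\dim \mathcal{N}+\dim G$, then the Zariski closure of the monodromy group of the smooth locus of $B'$ has dimension less than $\dim G$.
\end{lem}
\begin{proof}
Let $\theta$ be the connection form, and let $Z^{0}\subset Z$ be a smooth dense open set on which $\theta$ has constant rank.
Since $\theta$ vanishes on $\mathcal{N}$, this rank is less than $\dim G$.
In a local flat trivialization we have $\theta=\gamma^{-1}d\gamma$, where $\gamma$ is the projection to $G$.
By the constant rank theorem, the subspace $\theta(T_{z}Z^{0})\subset\mathfrak{g}$ is locally constant along the fibers of $\gamma|_{Z^{0}}$, and in particular along $\mathcal{N}$.
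It depends algebraically on $z$, so it is a constant subspace $\mathfrak{h}\subsetneq \mathfrak{g}$.
By the Maurer-Cartan equation, $\mathfrak{h}$ is a subalgebra.

Let $H$ be the smallest algebraic subgroup of $G$ whose Lie algebra contains $\mathfrak{h}$.
By Chevalley's theorem \cite[Corollary 7.9]{B}, we have $[\Lie H,\Lie H]=[\mathfrak{h},\mathfrak{h}]\neq\mathfrak{g}$.
Hence $\dim H<\dim G$.
The image of $Z^{0}$ in $\mathcal{P}/H$ is tangent to the horizontal foliation.
Over a dense open subset of $B'$, it is therefore a finite \'etale covering made of flat sections.
So the monodromy group of this open subset, which is that of the smooth locus of $B'$, has a finite orbit in $G/H$.
A subgroup of finite index is then contained in a conjugate of $H$.
\end{proof}

\end{appendix}

\begin{thebibliography}{99}
\bibitem{A} Andr\'e, Y.: {\it Mumford-Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. {\bf 82} (1992), 1--24.
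\bibitem{BCFN} Bl\'azquez-Sanz, D., Casale, G., Freitag, J., Nagloo, J.: {\it A differential approach to Ax-Schanuel, I}, arXiv:2102.03384.
\bibitem{BKL} Bloch, S., Kas, A., Lieberman, D.: {\it Zero cycles on surfaces with $p_{g}=0$}, Compositio Math. {\bf 33} (1976), 135--145.
\bibitem{BS} Bloch, S., Srinivas, V.: {\it Remarks on correspondences and algebraic cycles}, Amer. J. Math. {\bf 105} (1983), 1235--1253.
\bibitem{B} Borel, A.: {\it Linear algebraic groups}, second edition, Graduate Texts in Mathematics, 126, Springer, 1991.
\bibitem{BDPP} Boucksom, S., Demailly, J.-P., P\u{a}un, M., Peternell, T.: {\it The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. {\bf 22} (2013), 201--248.
\bibitem{CTV} Colliot-Th\'el\`ene, J.-L., Voisin, C.: {\it Cohomologie non ramifi\'ee et conjecture de Hodge enti\`ere}, Duke Math. J. {\bf 161} (2012), 735--801.
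\bibitem{D1} Deligne, P.: {\it Th\'eorie de Hodge, II, III}, Publ. Math. IH\'ES {\bf 40} (1971), 5--57; {\bf 44} (1974), 5--77.
\bibitem{D2} Deligne, P.: {\it La conjecture de Weil, II}, Publ. Math. IH\'ES {\bf 52} (1980), 137--252.
\bibitem{ES} Eterovi\'c, S., Scanlon, T.: {\it Likely intersections}, arXiv:2211.10592.
\bibitem{GHS} Graber, T., Harris, J., Starr, J.: {\it Families of rationally connected varieties}, J. Amer. Math. Soc. {\bf 16} (2003), 57--67.
\bibitem{G} Green, M.: {\it The period map for hypersurface sections of high degree of an arbitrary variety}, Compositio Math. {\bf 55} (1985), 135--156.
\bibitem{H1} Hu, W.: {\it The generalized Bloch conjecture for the quotient of certain Calabi-Yau varieties}, arXiv:0809.5070.
\bibitem{H2} Hu, W.: {\it Zero-cycles on quotients of multiple double covers and their products}, arXiv:2611.11829.
\bibitem{K} Kawamata, Y.: {\it Abundance theorem for minimal threefolds}, Invent. Math. {\bf 108} (1992), 229--246.
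\bibitem{KU} Khelifa, N., Urbanik, D.: {\it Existence and density of typical Hodge loci}, arXiv:2303.16179.
\bibitem{KM} Koll\'ar, J., Mori, S.: {\it Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics, 134, Cambridge University Press, 1998.
\bibitem{M} Murre, J. P.: {\it Abel-Jacobi equivalence versus incidence equivalence for algebraic cycles of codimension two}, Topology {\bf 24} (1985), 361--367.
\bibitem{O} OpenAI: {\it Bloch's conjecture for surfaces with $p_{g}=0$}, preprint (September 2026), github.com/openai/math.
\bibitem{OS} Ottem, J. C., Suzuki, F.: {\it A pencil of Enriques surfaces with non-algebraic integral Hodge classes}, Math. Ann. {\bf 377} (2020), 183--197.
\bibitem{P} Peters, C.: {\it Bloch-type conjectures and an example of a threefold of general type}, arXiv:0902.1960.
\bibitem{R} Roitman, A. A.: {\it The torsion of the group of $0$-cycles modulo rational equivalence}, Ann. of Math. (2) {\bf 111} (1980), 553--569.
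\bibitem{S} Suzuki, F.: {\it A remark on a $3$-fold constructed by Colliot-Th\'el\`ene and Voisin}, arXiv:1805.01067.
\bibitem{T} Totaro, B.: {\it The integral Hodge conjecture for $3$-folds of Kodaira dimension zero}, J. Inst. Math. Jussieu {\bf 20} (2021), 1697--1717.
\bibitem{Vi} Viehweg, E.: {\it Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, in {\it Algebraic varieties and analytic varieties (Tokyo, 1981)}, 329--353, Adv. Stud. Pure Math., 1, North-Holland, 1983.
\bibitem{V1} Voisin, C.: {\it Sur les z\'ero-cycles de certaines hypersurfaces munies d'un automorphisme}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) {\bf 19} (1992), 473--492.
\bibitem{V2} Voisin, C.: {\it Hodge theory and complex algebraic geometry. II}, Cambridge Studies in Advanced Mathematics, 77, Cambridge University Press, 2003.
\bibitem{V3} Voisin, C.: {\it On integral Hodge classes on uniruled or Calabi-Yau threefolds}, in {\it Moduli spaces and arithmetic geometry}, 43--73, Adv. Stud. Pure Math., 45, Math. Soc. Japan, 2006.
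\bibitem{V4} Voisin, C.: {\it The generalized Hodge and Bloch conjectures are equivalent for general complete intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) {\bf 46} (2013), 449--475.
\bibitem{W} Walker, M. E.: {\it The morphic Abel-Jacobi map}, Compos. Math. {\bf 143} (2007), 909--944.
\end{thebibliography}
\end{document}
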